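\documentclass{amsart}
\usepackage{amssymb}
\def\C{\mathbf C}
\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\A{\mathbf A}
\def\G{\mathbf G}
\def\q{\mathfrak q}
\def\p{\mathfrak p}
\def\T{\mathcal T}
\def\N{\mathcal N}
\def\Ker{\operatorname{Ker}}
\def\Gal{\operatorname{Gal}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The solvable congruence subgroup property for lattices in $Sp(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf 0. Introduction}

\medskip

An arithmetic group has the {\bf congruence subgroup property} (CSP) if its congruence kernel is finite. Serre \cite{S} conjectured that this never happens in rank one. For many lattices in $SO(n,1)$ and $SU(n,1)$ the conjecture holds because some congruence subgroup has infinite abelianization (\cite{M}, \cite{K}). Lattices in $Sp(n,1)$, $n\geq 2$, are different: they have property $(T)$, and they are super-rigid and arithmetic (\cite{Co}, \cite{GS}).

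In \cite{L}, Lubotzky extended the counter-examples of \cite{BL} to Platonov's conjecture to these lattices, and suggested that they may have the CSP after all. He observed that the proper quotients of such a lattice would then have only finitely many finite quotients, so that some hyperbolic group would fail to be residually finite. Such a hyperbolic group has now been found by other means \cite{O}. The question on the lattices has remained open. We know of no result in the literature which controls even the abelian quotients of all the congruence subgroups of one of them.

In this paper we confirm Lubotzky's suggestion for all finite quotients of order prime to a single prime, and, for most lattices, for all solvable quotients.

Let $n\geq 2$. Up to commensurability, the lattices in $Sp(n,1)$ arise as follows. Let $k$ be a totally real field with a real place $v_0$, and $D$ a totally definite quaternion algebra over $k$. Let $(V,h)$ be a hermitian right $D$-space of dimension $n+1$, of signature $(n,1)$ at $v_0$ and positive definite at the other real places. Put $G=U(V,h)$. The {\bf congruence subgroups} are the groups $L=G(k)\cap K$, with $K$ compact and open in the group $G(\A)$ of finite ad\`elic points. They are non-uniform exactly when $k=\Q$.

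The congruence kernel $C$ is the kernel of $\hat L\to K$. It is normal in the arithmetic completion $\hat G$ of $G(k)$. Let $C^0$ be the closure of $[\hat G,C]$. Then $C/C^0$ is dual to the metaplectic kernel and has order at most two, and the CSP is equivalent to $C^0=1$ (\cite{PR2}, Theorems 2 and 3). We call a finite quotient of $L$ {\bf almost congruence} if $C^0$ maps trivially to it. In that case some congruence subgroup has image of order at most two.

\begin{thm*}
Let $L$ be a congruence subgroup of $G(k)$.
\begin{enumerate}
\item[(a)] Suppose that $D$ ramifies at a place of odd residue characteristic $q$. Then $C^0$ has no non-trivial finite quotient of order prime to $q$. In particular, every finite quotient of $L$ of order prime to $q$ is almost congruence.
\item[(b)] Suppose that $D$ ramifies at places of two different odd residue characteristics. Then $C^0$ is topologically perfect. In particular, every finite solvable quotient of $L$ is almost congruence.
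\end{enumerate}
\end{thm*}

There is no restriction on the level of $L$, at the ramified places or elsewhere. Over $\Q$ the number of ramified primes is odd. So part (b) covers every commensurability class of non-uniform lattices for which the discriminant of $D$ is not a prime.

The proof has four ingredients:
\begin{enumerate}
\item The known cases of the CSP in higher rank.
\item The canonical models of the Shimura curves and Picard modular surfaces which lie in the locally symmetric space of $L$. That space is not an algebraic variety, but a finite cover of it restricts to algebraic covers of these.
\item Carayol's description \cite{Ca} of the action of inertia on the cohomology of Shimura curves.
\item The description of tame covers of a curve by its stable reduction.
\end{enumerate}

The idea is to show that, on suitable Shimura curves, the Hecke translates of a given cover have bounded level at the ramified place. The local group of such a curve is the norm one group of a division algebra, and its filtration has jumps at the integers and the half-integers. A torus of symmetries removes the integral jumps, and the Galois group removes the others.

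Some of the ideas have precedents. Deducing centrality from commuting subgroups goes back to Kneser and Rapinchuk (see \cite{PR3}). Ihara \cite{I} recognized congruence covers of modular curves from their reductions. Comparing a cover with its Hecke translates is a key step in \cite{CDT}. The parity obstruction which we use is the one behind Tunnell's dichotomy \cite{T}.

We do not obtain the full CSP. In \S5 we give some consequences of the theorem and say exactly what is left.

\section{Reflections detect the congruence kernel}

Until the end of \S4, $\q$ is a place of odd residue characteristic $q$ at which $D$ ramifies. A subscript $\q$ denotes completion. Fix a quadratic subfield $E\subset D$ such that $E_\q$ is the unramified quadratic extension of $k_\q$. It is a CM field. For an integer $i\geq 1$ put
$$
E^1_i=\{t\in E_\q \mid t\bar t=1,\ t\equiv 1 \bmod \q^i\}.
$$

An $E$-subspace $W\subset V$ of dimension $2$ or $3$ is {\bf admissible} if $h|_W$ is $E$-valued, non-degenerate, and indefinite at $v_0$. We regard $U(W)$ as a subgroup of $G$, acting trivially on $(WD)^\perp$. A {\bf local type} is an $E_\q$-subspace of $V_\q$ of dimension $2$ or $3$ on which $h$ is $E_\q$-valued and non-degenerate.

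Tuples of vectors with a given invertible Gram matrix form a homogeneous space, and orbit maps over $k_\q$ are open. So if a basis of a local type is moved slightly, keeping its Gram matrix $E_\q$-valued, the new span is the image of the old one under an element of $G(k_\q)$ close to $1$. The same holds for planes in a three-dimensional $W_\q$, with $SU(W)$ in place of $G$.

In this section $\G$ is either $G$, or $SU(W)$ with $W$ admissible of dimension $3$. It is simply connected and isotropic at all finite places. It has strong approximation, and $\G(k)$ has no proper non-central normal subgroup (\cite{PlR}, Chapters 7 and 9). We have an exact sequence
$$
1\to C\to\hat\G\xrightarrow{\ \pi\ }\G(\A)\to 1,
$$
and $C^0$ is the closure of $[\hat\G,C]$. We use three known facts.
\begin{enumerate}
\item[(A)] $[C:C^0]\leq 2$. For $\G=SU(W)$ we have $C=C^0$, since $SU(2,1)$ is not topologically simply connected (\cite{PR1}; \cite{PR2}, \S3 and Theorem 3).
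\item[(B)] The congruence kernel of $\G$ relative to the infinite places together with a set $T$ of finite places is trivial in the following two cases: $T$ consists of all finite places other than $\q$ \cite{PR3}; or $\G=G$ and $T=\{\q\}$ (\cite{PlR}, \S9.5, together with \cite{PR1}).
\item[(C)] For a finite place $\p$, every proper open subgroup of $\G(k_\p)$ is compact \cite{P}.
\end{enumerate}

\begin{lem}\label{normal}
Let $T$ be as in {\rm (B)}. If an open subgroup $N$ of $C$ is normalized by $\pi^{-1}(\G(k_\p))$ for every $\p\in T$, then $N\supseteq C^0$.
\end{lem}

\begin{proof}
The normalizer of $N$ is open, so it contains $\mathcal G=\pi^{-1}(\G(\A_T))$, where $\A_T$ is the ring of ad\`eles at $T$.

Let $R$ be the intersection of the open subgroups of finite index in $\mathcal G$. It is normal in $\hat\G$. It maps onto $\G(\A_T)$, since that group has no proper open subgroup of finite index and $C$ is compact. So $\hat\G/R$ is an extension, by $C/(C\cap R)$, of the group of ad\`elic points away from $T$. The preimage in it of a compact open subgroup is a profinite group in which the corresponding $T$-arithmetic group is dense. By (B) we get $C\subseteq R$, and so $R=\mathcal G$.

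Hence $\mathcal G$ acts trivially on $C/N$, and $N$ contains the closure $C_1$ of $[\mathcal G,C]$. If $y\in\hat\G$ has trivial components at $T$, then $x\mapsto[y,x]$ is a continuous homomorphism from $\mathcal G$ to the profinite group $C/C_1$. It must be trivial. Thus $C/C_1$ is central in $\hat\G/C_1$, which means that $C^0\subseteq C_1$.
\end{proof}

A vector $x$ of $V$ (of $W$, if $\G=SU(W)$) is {\bf negative} if $h(x,x)<0$ at $v_0$. Let $\iota_x\in\G(k)$ be the involution which is $1$ on the line of $x$ and $-1$ on its orthogonal complement.

\begin{lem}\label{far}
Let $N$ be an open normal subgroup of $C$. Every non-empty open subset of $V_\q$ (resp.\ $W_\q$) contains a negative vector $x$ with
$$
C^0\subseteq N\cdot\iota_xN\iota_x .
$$
\end{lem}

\begin{proof}
Some open subgroup $M$ of $\hat\G$ acts trivially on $C/N$. It normalizes every normal subgroup $N'$ of $C$ containing $N$. There are finitely many such $N'$. For each of them which does not contain $C^0$, use Lemma \ref{normal} to choose $\p\neq\q$ such that $\pi^{-1}(\G(k_\p))$ does not normalize $N'$.

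At each of these places $\pi(M)$ contains a compact open subgroup $R_\p$. Its fixed set in the building is bounded. If $\langle R_\p,\iota_xR_\p\iota_x\rangle$ is bounded, then $\iota_x$ fixes a point of that set, and so lies in a compact set independent of $x$. The conjugacy class of $\iota_x$ in $\G(k_\p)$ is unbounded. By weak approximation and (C), we can therefore choose a negative $x$ in the given open set so that $R_\p$ and $\iota_xR_\p\iota_x$ generate $\G(k_\p)$ at all the chosen places.

The group $N\cdot\iota_xN\iota_x$ is normalized by $C$, $M$ and $\iota_xM\iota_x$. So it is none of the excluded groups $N'$.
\end{proof}

The next lemma is where rank one is used: two points always lie on a Shimura curve.

\begin{lem}\label{curves}
Let $\Pi$ be a two-dimensional local type (contained in $W_\q$, if $\G=SU(W)$). Let $\N$ be an open subgroup of $\G(k_\q)$, and $x$ a negative vector in $\N\Pi$. For every $\xi\in C$, the element $\iota_x\xi\iota_x\xi^{-1}$ is a limit in $\hat\G$ of elements $\gamma$, each of which lies in $SU(W')(k)$ for an admissible plane $W'$ (resp.\ $W'\subset W$) with $W'_\q=\kappa\Pi$ for some $\kappa\in\N$.
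\end{lem}

\begin{proof}
We may assume that $x\in\Pi$. For $g\in\G(k)$ put
$$
y=gx\cdot h(gx,x),\qquad W'=xE+yE .
$$
Then $h(x,y)\in k$, so $h$ is $E$-valued on $W'$.

Choose $t_i\to1$ in $SU(\Pi)$ with $t_ix\notin xE_\q$ and $h(t_ix,x)\neq0$. If $g$ is close enough to some $t_i$ at $\q$, then $x,y$ is close to a basis of $\Pi$, so $W'_\q=\kappa\Pi$ with $\kappa\in\N$. The plane $W'$ is admissible, because it is non-degenerate and contains $x$. Moreover
$$
\gamma=\iota_xg\iota_xg^{-1}=\iota_x\iota_y\in SU(W')(k).
$$
As $\pi$ is open and $\G(k)$ is dense in $\hat\G$, the element $\xi$ is a limit of such $g$.
\end{proof}

Note that $\N\Pi$, as a set of vectors, has non-empty interior. So Lemmas \ref{far} and \ref{curves} can be applied to the same $x$.

\section{When a cover of a Shimura curve descends}

From now on a {\bf torsor} is an \'etale torsor under a finite group $S$ of order prime to $q$. On a connected variety it is a conjugacy class of homomorphisms $\pi_1\to S$. It is {\bf invariant} under a group of automorphisms if its isomorphism class is. Two elementary facts will be used throughout.

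First, pulling back along a connected cover of $q$-power degree is injective on isomorphism classes. Indeed, a subgroup of $q$-power index has the same image in $S\times S$ as the whole group. Second, a torsor which is invariant under a pro-$q$ group can be given a compatible action of that group, by the Schur--Zassenhaus theorem. In particular, invariant torsors descend along Galois covers of $q$-power degree.

Cohomology has coefficients in $\bar\Q_\ell$, with $\ell\neq q$. The following lemma lets us pass from cohomology to arbitrary torsors.

\begin{lem}\label{tame}
Let $Y$ be a smooth connected projective curve over $\bar\Q_q$. Let a pro-$q$ group $P$ act continuously on $Y$, semilinearly with respect to elements of the wild inertia group. Let $P_1$ be a closed normal subgroup. Suppose that $H^1(Y)^{P_1}=H^1(Y)^P$, and that this space has dimension at least $4$. Then every $P_1$-invariant torsor on $Y$ is $P$-invariant.
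\end{lem}

\begin{proof}
The group $P$ acts on the stable reduction $X$ of $Y$ through a finite $q$-group of $\bar{\mathbf F}_q$-automorphisms. As $q$ is odd, it never interchanges the two branches at a node. So $X_1=X/P_1$ is a nodal curve, whose dual graph is the quotient of that of $X$.

The space $H^1(Y)$ has a $P$-stable filtration with three graded pieces: $H^1$ of the dual graph, $H^1$ of the normalization of $X$, and $H_1$ of the dual graph. Their $P_1$-invariants are the corresponding spaces for $X_1$. Hence $X_1$ has arithmetic genus at least $2$, and $P$ acts trivially on $H^1(X_1)$.

Let $X_2\subseteq X_1$ be obtained by repeatedly deleting smooth rational components which meet the rest in one point. The stable contraction of $X_2$ has no non-trivial automorphism acting trivially on $H^1$ (\cite{DM}, Theorem 1.13). So $P$ acts trivially on it. Each contracted component is then a projective line with two $P$-fixed points, on which a $q$-group acts trivially. Thus $P$ acts trivially on $X_2$.

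Now recall the description of torsors on $Y$ in terms of $X$ \cite{Sa}. At a node, the categories of covers of order prime to $q$ of the two punctured branches are identified, through the annulus above the node. A torsor on $Y$ is the same as a torsor on the smooth locus of $X$, together with an isomorphism at each node between its restrictions to the two branches. This description is functorial for the action of $P$.

Give a $P_1$-invariant torsor a compatible action of $P_1$. The stabilizer of a point acts on the fibre through a homomorphism to $S$, hence trivially. At a node, the maps from the branches of $X$ to those of $X_1$ are totally ramified of $q$-power degree, so they induce equivalences on covers of order prime to $q$. Therefore the torsor descends to gluing data of the same kind on $X_1$.

Torsors on the affine line are trivial. So the data are trivial on the deleted components, and amount to gluing data on $X_2$. Since $P$ acts trivially on $X_2$, it can act on these only by twisting the identifications at the nodes. It does so through a homomorphism to a product of copies of $\prod_{p\neq q}\Z_p$, and this homomorphism is trivial.
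\end{proof}

Embed $E$ in $\C$ over $v_0$, and fix a place of $\bar\Q\subset\C$ above $\q$. For $r>0$ let $I^r$ be the ramification group at this place, in the upper numbering over $k_\q$. It is a pro-$q$ subgroup of $\Gal(\bar\Q/E)$.

For admissible $W$, let $Sh(W)$ be the tower of Shimura varieties attached to $U(W)$ and to the ball $\mathbf B_W$ of negative lines in $W\otimes_E\C$. The Hodge structure of a line acts by $z/\bar z$ on the line and trivially on its complement. We use the following properties of canonical models (\cite{De}; see also \cite{GGP}, \S27).

The tower and the action of $U(W)(\A)$ are defined over $E$, and so are the maps $Sh(W)\to Sh(W')$ for $W\subset W'$. The group $U(W)(\A)$ permutes the geometric components through the determinant. An element $\sigma\in I^r$ permutes them as does an element of $U(W)(k_\q)$ with determinant $\nu(\sigma)=(s/\bar s)^{\pm1}$. Here $s\in E_\q^\times$ corresponds to $\sigma$ by local class field theory, and the sign is fixed. Since $E_\q/k_\q$ is unramified,
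\begin{equation}\label{nu}
\nu(I^r)=E^1_{\lceil r\rceil}.
\end{equation}

All levels will have the form $K=K^\q K_\q\subset G(\A)$ with $K^\q$ neat. The neutral component of $Sh(W)$ at level $K\cap U(W)(\A)$ is then
$$
Y_W(K)=(SU(W)(k)\cap K)\backslash\mathbf B_W .
$$

For the rest of this section let $W$ be an admissible plane with $W_\q$ anisotropic. Then $H=SU(W)$ is the norm one group of a quaternion algebra $B$, and $B_\q$ is a division algebra. Let $\mathfrak P$ be its maximal ideal. For positive $r\in\frac12\Z$ put
$$
H_r=H(k_\q)\cap(1+\mathfrak P^{2r}),\qquad Y_r=(H(k)\cap K^\q H_r)\backslash\mathbf B_W .
$$
The $Y_r$ are projective curves of genus at least $2$, on which $H(k_\q)$ acts. Let $Z_i\cong E^1_i$ be the corresponding group of scalars in $U(W)(k_\q)$.

For $\sigma\in I^r$ let $z(\sigma)\in Z_1$ be the scalar with square $\nu(\sigma)$, and put
$$
\tilde\sigma=\sigma\circ z(\sigma)^{-1}.
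$$
This preserves every component of $Sh(W)$ and commutes with $H(\A)$. We let $I^r$ act by $\tilde\sigma$ on the curves $Y_s$, and on the inverse limit $Y_\infty$ of all the congruence quotients of $\mathbf B_W$ for $H$.

\begin{lem}\label{depth}
For all positive $r\in\frac12\Z$ we have $H^1(Y_\infty)^{I^r}=H^1(Y_\infty)^{H_r}$.
\end{lem}

\begin{proof}
The curve $Y_\infty$ is also the neutral component of the Shimura curve $Sh(B^\times)$ (\cite{De}, \S2.1). There too we may correct $\sigma$ by a central element of $1+\q$, to get an action $\tilde\sigma'$ which preserves the components.

The actions $\tilde\sigma$ and $\tilde\sigma'$ cover the same action on the Shimura curve of the adjoint group. The group of $Y_\infty$ over the neutral component of that curve is the image of the centre of $H(\A)$. It has exponent two and commutes with both actions. So the two actions differ by a homomorphism from $I^r$ to a group of exponent two. As $q$ is odd, they coincide.

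It is therefore enough to prove the equality in $H^1(Sh(B^\times))$. By Carayol \cite{Ca}, this space is a sum $\bigoplus\tau_f\otimes\rho_\tau$ over automorphic representations $\tau$ of $B^\times$. Up to duality and an unramified twist, the restriction of $\rho_\tau$ to the decomposition group at $\q$ is the Langlands parameter of $\tau_\q$.

A finite order character $\mu$ of the reduced norm defines a locally constant function on $Sh(B^\times)$. Multiplication by it carries the summand of $\tau$ to that of a twist of $\tau$, and commutes with $H(\A)$ and with $\tilde\sigma'$. So we may assume that the central character of $\tau$ is trivial on $1+\q$. Then $\tilde\sigma'$ acts as $\rho_\tau(\sigma)$, and $\det\rho_\tau$ is trivial on wild inertia.

The local correspondence for $B_\q^\times$ preserves depth \cite{ABPS}. That is, $\tau_\q$ is trivial on $1+\mathfrak P^{2r}$ if and only if $\rho_\tau$ is trivial on $I^r$. The group $1+\mathfrak P^{2r}$ is the product of $H_r$ and a subgroup of $1+\q$. So $H_r$ acts trivially if and only if $I^r$ does. If they act non-trivially, neither has a non-zero fixed vector: $H_r$ is normal in $B_\q^\times$, and $\rho_\tau(I^r)$ is a finite subgroup of odd order in $SL_2$.
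\end{proof}

\begin{prop}\label{descend}
Let $r\in\frac12\Z$ be positive.
\begin{enumerate}
\item[(i)] Every torsor on $Y_r$ is $I^r$-invariant.
\item[(ii)] Every $I^r$-invariant torsor on $Y_{r+1/2}$ descends to $Y_r$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{depth}, $I^r$ acts trivially on $H^1(Y_r)$, and $H^1(Y_{r+1/2})^{I^r}=H^1(Y_r)$. For (i), apply Lemma \ref{tame} to $Y_r$ with $P=I^r$ and $P_1=1$. For (ii), apply it to $Y_{r+1/2}$ with $P=H_r\times I^r$ and $P_1=I^r$.
\end{proof}

\section{Galois invariance spreads from curves to surfaces}

Let $K=K^\q K_\q$ with $K^\q$ neat and $K_\q$ pro-$q$. Let $\varphi:G(k)\cap K\to S$ be a homomorphism, where $q\nmid|S|$. For each admissible $W$, the restriction of $\varphi$ defines a torsor $\T_W$ on $Y_W(K)$. We say that $W$ {\bf has type} $\Pi$ if $W_\q=\kappa\Pi$ for some $\kappa\in K_\q$.

Fix an integer $c\geq1$ and a non-isotropic vector $e\in V_\q$. Let $U_e$ be the group of the maps which send $e$ to $et$, with $t\in E^1_c$, and are trivial on $(eD_\q)^\perp$. Assume that $U_e\subseteq K_\q$.

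Suppose that $e\in\Pi$ and that $W$ has type $\Pi$. Then the determinants of $K_\q\cap U(W)(k_\q)$ include $E^1_c$. By \eqref{nu}, the Galois action of $I^c$ itself, with no correction, preserves $Y_W(K)$. We call a local type $\Pi$ {\bf good} if $e\in\Pi$ and $\T_W$ is invariant under this action for every admissible $W$ of type $\Pi$.

\begin{lem}\label{extend}
Let $\Pi\subset\Sigma$ be local types of dimensions $2$ and $3$. Every admissible plane of type $\Pi$ lies in an admissible space of type $\Sigma$.
\end{lem}

\begin{proof}
Let $W_\q=\kappa\Pi$. Let $b$ span the orthogonal complement of $\kappa\Pi$ in $\kappa\Sigma$. Approximate $b$ by a vector $b'\in(WD)^\perp$, and take $W+b'E$.
\end{proof}

\begin{prop}\label{spread}
Let $\Pi\subset\Sigma$ be local types of dimensions $2$ and $3$, with $e\in\Pi$. Then $\Pi$ is good if and only if $\Sigma$ is.
\end{prop}

\begin{proof}
If $\Sigma$ is good, then $\Pi$ is good by Lemma \ref{extend}, because the maps from curves to surfaces commute with $I^c$.

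Suppose that $\Pi$ is good, and let $W$ be admissible with $W_\q=\kappa\Sigma$, $\kappa\in K_\q$. Put $\G=SU(W)$ and $\Gamma=\G(k)\cap K$. The surface $Y_W(K)$ is defined over the fixed field of $I^c$. Its fundamental group $\mathcal E$ over that field is an extension of $I^c$ by $\hat\Gamma$.

Let $\Lambda$ be the intersection of the $\mathcal E$-conjugates of $\Ker(\varphi|_{\hat\Gamma})$. Then $Q=\hat\Gamma/\Lambda$ is finite, of order prime to $q$. By the Schur--Zassenhaus theorem, $Q$ has a complement $P$ in $\mathcal E/\Lambda$, and all complements are conjugate. Let $F$ be the centralizer of $P$ in $Q$. It suffices to show that $F=Q$.

\smallskip
{\bf Claim 1:} If $W'\subset W$ is an admissible plane of type $\Pi$, then the image $Q'$ of $SU(W')(k)\cap K$ in $Q$ is conjugate to a subgroup of $F$.

Indeed, $\T_{W'}$ is invariant. So the $\mathcal E$-conjugates of $\varphi$ all restrict on this subgroup to $S$-conjugates of $\varphi$. Hence $\varphi$ is injective on $Q'$. The image in $\mathcal E/\Lambda$ of the fundamental group of $Y_{W'}(K)$, over the same field, contains a complement $P'$. It acts on $Q'\cong\varphi(Q')$ by automorphisms induced by elements of $S$. As $P'$ is pro-$q$, it acts trivially. Since $P'$ is conjugate to $P$, the claim follows.

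\smallskip
Let $R$ be the image in $Q$ of the congruence kernel $C$ of $\G$.

\smallskip
{\bf Claim 2:} $Q=RF$.

The group $Q/R$ is a congruence quotient of $\Gamma$ of order prime to $q$. So it is a quotient of the group of a cover obtained by shrinking the level away from $\q$ only. The neutral component at this smaller level is still preserved by $I^c$, and its covering transformations are Hecke operators, which commute with $I^c$. So $P$ acts trivially on $Q/R$. Fixed points lift under a coprime action, and the claim follows.

\smallskip
Now put $N=\Lambda\cap C$ and $\N=K_\q\cap\G(k_\q)$. By Lemma \ref{far} and (A), there is a negative $x\in\N\kappa\Pi$ with $C=N\cdot\iota_xN\iota_x$. Thus every element of $R$ is the image of $\iota_x\xi\iota_x\xi^{-1}$ for some $\xi\in N$. By Lemma \ref{curves} and Claim 1, it is conjugate in $Q$ to an element of $F$. By Claim 2, it is conjugate in $R$ to an element of $R\cap F$. A finite group is not the union of the conjugates of a proper subgroup. So $R\subseteq F$, and $Q=F$.
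\end{proof}

\section{The main result}

We now combine the two previous sections in a configuration which exists because $D_\q$ is a division algebra.

Let $\varpi$ be a uniformizer of $k_\q$. Write $D_\q=E_\q\oplus E_\q j$, with $j^2=\varpi$ and $tj=j\bar t$ for $t\in E_\q$. A hermitian space over $D_\q$ is determined by its dimension. So $V_\q$ contains orthogonal vectors $f_1,f_2,e$ of norms $1,-1,\varpi$. The vector $f_2j$ has norm $\varpi$. Consider the local types
$$
\begin{aligned}
\Pi_0&=f_1E_\q+eE_\q, &\qquad \Sigma_0&=f_1E_\q+f_2E_\q+eE_\q,\\
\Pi&=f_1E_\q+f_2jE_\q, & \Sigma&=f_1E_\q+f_2jE_\q+eE_\q .
\end{aligned}
$$
The planes $\Pi_0$ and $\Pi$ both have Gram matrix $\mathrm{diag}(1,\varpi)$, so they are anisotropic.

We need three kinds of elements of $G(k_\q)$, all trivial on the orthogonal complement of $f_1D_\q+f_2D_\q$.

The element $a$ multiplies $f_1\pm f_2$ by $\varpi^{\pm1}$. It preserves $\Sigma_0$ and fixes $e$.

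For $t\in E_\q$ of norm one, $\theta_t$ sends $f_i$ to $f_it$. It commutes with $a$, and acts on $\Pi$ as $\mathrm{diag}(t,\bar t)$. So the $\theta_t$ form an unramified torus in $SU(\Pi)$.

For $\alpha,\beta\in k_\q$ with $\alpha^2+\varpi\beta^2=1$ and $\beta\neq0$, let $g\in SU(\Pi)$ be given by
$$
gf_1=f_1\alpha+f_2j\beta,\qquad g(f_2j)=-f_1\varpi\beta+f_2j\alpha .
$$
It can be taken as close to $1$ as we like. A direct computation gives
\begin{equation}\label{unbounded}
a^{-m}ga^m(f_1-f_2)=(f_1-f_2)\alpha+(f_1+f_2)j\beta\varpi^{-2m}.
\end{equation}

\begin{thm}\label{main}
Let $L$ be a congruence subgroup, and $\varphi:\hat L\to S$ a continuous homomorphism to a finite group of order prime to $q$. Then $\varphi(C^0)=1$.
\end{thm}

\begin{proof}
Shrinking $L$, we may assume that $L=G(k)\cap K$, where $K=K^\q K_\q$ with $K^\q$ neat and $K_\q$ pro-$q$. Choose an integer $c\geq1$ so large that $K_\q$ contains $U_e$, the elements $\theta_t$ with $t\in E^1_c$, and the groups $H_c$ and $Z_c$ of the plane $\Pi_0$. Choose $g$ as above in the group $H_c$ of the plane $\Pi$.

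Let $m\geq1$, and put $K'=a^mKa^{-m}$. By strong approximation there is $b\in G(k)\cap a^mK$. Put
$$
L'=bLb^{-1}=G(k)\cap K',\qquad \varphi'(\gamma)=\varphi(b^{-1}\gamma b).
$$
The group $K'_\q$ still contains $U_e$ and the $\theta_t$ with $t\in E^1_c$, since these commute with $a$. We apply \S3 to $(K',\varphi')$, with the same $c$ and $e$. It is essential that $c$ does not depend on $m$.

\smallskip
{\bf Step 1:} $\Sigma$ is good.

Let $W$ be an admissible plane of type $a^m\Pi_0$. Then $K'_\q$ contains its groups $H_c$ and $Z_c$. So for $\sigma\in I^c$ the actions of $\sigma$ and $\tilde\sigma$ on $Y_W(K')$ agree, and $Y_c\to Y_W(K')$ is an equivariant cover of $q$-power degree. By Proposition \ref{descend}(i), $\T_W$ is invariant. Thus $a^m\Pi_0$ is good. Now apply Proposition \ref{spread} three times, along the chain
$$
a^m\Pi_0\ \subset\ \Sigma_0\ \supset\ \Pi_0\ \subset\ \Sigma .
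$$

\smallskip
{\bf Step 2:} Fix an integer $s\geq c$ such that $K'_\q$ contains the groups $H_s$ and $Z_s$ of $\Pi$. If $W$ is an admissible plane of type $\Pi$, then the pull-back of $\T_W$ to $Y_s$ descends to $Y_c$.

By Lemma \ref{extend}, $W$ lies in an admissible $W'$ of type $\Sigma$. Let $f$ be the natural map from $Sh(W)$, at level $(K^\q\cap U(W)(\A))H_sZ_s$, to $Sh(W')$, at level $K'\cap U(W')(\A)$. For $z\in Z_c$ we have $\det z\in E^1_c$, so $f\circ z$ maps $Y_s$ into the neutral component $Y_{W'}(K')$. Put
$$
\T_z=(f\circ z)^*\T_{W'} .
$$
This is a torsor on $Y_s$, and $\T_1$ is the pull-back of $\T_W$. The maps $f$ and $z$ commute with the Galois action, and $\T_{W'}$ is invariant by Step 1. Hence
\begin{equation}\label{galois}
\tilde\sigma^*\T_z\cong\T_{z\,z(\sigma)^{-1}}\qquad(\sigma\in I^c).
\end{equation}

We show by descending induction on $r\in\frac12\Z$, $c\leq r\leq s$, that all the $\T_z$ descend to $Y_r$. Suppose that they descend to $Y_{r+1/2}$.

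Let $r$ be an integer, and write $W_\q=\kappa\Pi$ with $\kappa\in K'_\q$. The group $H_r/H_{r+1/2}$ is the group of elements of trace zero in the residue field of $B_\q$. So it is filled out by the elements $\kappa\theta_t\kappa^{-1}$ with $t\in E^1_r$. These lie in $K'_\q$ and commute with $z$, so they fix $\T_z$. Thus $\T_z$ descends to $Y_r$.

Let $r$ not be an integer, and let $\sigma\in I^r$. By \eqref{nu} there is $\sigma_1\in I^{r+1/2}$ with $z(\sigma_1)=z(\sigma)$. By \eqref{galois} and Proposition \ref{descend}(i),
$$
\tilde\sigma^*\T_z\cong\tilde\sigma_1^*\T_z\cong\T_z .
$$
So $\T_z$ is $I^r$-invariant, and it descends to $Y_r$ by Proposition \ref{descend}(ii).

\smallskip
{\bf Step 3:} Choose $u\in G(k)\cap K'g$, and put $\N=K'_\q\cap g^{-1}K'_\q g$. Let $x\in\N\Pi$ be negative, let $\xi\in C$, and put $\eta=\iota_x\xi\iota_x\xi^{-1}$. Then $\varphi'(u\eta u^{-1})$ is conjugate to $\varphi'(\eta)$ in $S$.

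By Lemma \ref{curves}, $\eta$ is a limit of elements $\gamma\in H(k)$, where $H=SU(W)$ and $W_\q=\kappa\Pi$ with $\kappa\in\N$. The plane $W$ varies with $\gamma$. Since $\pi(\eta)=1$ and $\N$ is compact, we may assume that $\gamma\in K^\q H_s$ and that $u\gamma u^{-1}\in L'$.

We have $\kappa g\kappa^{-1}\in H_c\cap K'_\q g$. By strong approximation for $H$, there is an element $u_W\in H(k)\cap K^\q H_c$ which lies in $K'g$. Then $u_W\in L'u$.

By Step 2, the restriction of $\varphi'$ to $H(k)\cap K^\q H_s$ extends to a homomorphism from $H(k)\cap K^\q H_c$ to $S$. The first group is normal in the second. So $\varphi'(u_W\gamma u_W^{-1})$ is conjugate to $\varphi'(\gamma)$, and hence so is $\varphi'(u\gamma u^{-1})$. Now pass to the limit.

\smallskip
{\bf Step 4:} Let $N'=C\cap\Ker\varphi'$. Then $u$ normalizes $N'\cap C^0$.

Put $N''=u^{-1}N'u$ and $N_1=N'\cap N''$. By Lemma \ref{far}, choose a negative $x\in\N\Pi$ such that $N_2=\iota_xN_1\iota_x$ satisfies $C^0\subseteq N_1N_2$. Step 3, applied to all $\xi\in N_1$, gives
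$$
N_2\cap N'=N_2\cap N''.
$$
Write an element of $C^0$ as $n_1n_2$ with $n_i\in N_i$. It lies in $N'$ if and only if $n_2$ does, and likewise for $N''$. So $C^0\cap N'=C^0\cap N''$, as claimed.

\smallskip
To conclude, let $N=C^0\cap\Ker\varphi$. It is open in $C$, by (A). Its normalizer in $\hat G$ contains $\hat L$, and by Step 4 it contains $b^{-1}ub$. So the image of the normalizer in $G(\A)$ contains $K$ and $a^{-m}ga^m$. This holds for every $m\geq1$. By \eqref{unbounded} and (C), the image contains $G(k_\q)$. Lemma \ref{normal}, with $T=\{\q\}$, now gives $N=C^0$.
\end{proof}

\begin{proof}[Proof of the Theorem in the introduction]
Let $N$ be an open normal subgroup of $C^0$ of index prime to $q$. Let $N_1$ be the intersection of its conjugates under $C$. There are at most two of these, and $q$ is odd, so $C/N_1$ has order prime to $q$.

Choose an open normal subgroup $M$ of $\hat L$ with $M\cap C\subseteq N_1$. Then $CM$ is the profinite completion of a congruence subgroup, and $CM/N_1M\cong C/N_1$. Theorem \ref{main} gives $C^0\subseteq N_1$. This proves (a).

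For (b), suppose that $C^0$ has a quotient of prime order $\ell$. One of the two residue characteristics is different from $\ell$, which contradicts (a). So $C^0$ is topologically perfect, and its image in any finite solvable group is trivial.
\end{proof}

\section{Consequences, and what is left of the problem}

The first corollary includes the solvable form of the conclusion which was drawn from the CSP in \cite{L}, Remark 4.1.

\begin{cor}
Suppose that $D$ ramifies at places of two different odd residue characteristics. Let $L=G(k)\cap K$ be any congruence subgroup.
\begin{enumerate}
\item[(i)] The map $H_1(L,\Z)\to K^{ab}$ is onto, with kernel of order at most two.
\item[(ii)] For every prime $\ell$, the pro-$\ell$ completion of $L$ is $\ell$-adic analytic.
\item[(iii)] For every infinite normal subgroup $R$ of $L$, the prosolvable completion of $L/R$ is finite.
\end{enumerate}
\end{cor}

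\begin{proof}
The prosolvable completion of $L$ is that of $\hat L/C^0$, which is an extension of $K$ by a group of order at most two. Since $H_1(L,\Z)$ is finite, this gives (i).

For (ii), $K$ is the product of a compact open subgroup at finitely many places and of perfect groups at the others. In a pro-$\ell$ quotient the latter die, and so does an open normal subgroup at each remaining place prime to $\ell$. What is left is $\ell$-adic analytic.

For (iii), the closure of $R$ in $K$ is open (\cite{L}, Remark 4.1). So its closure in $\hat L/C^0$ has finite index.
\end{proof}

Part (a) also says something about non-solvable quotients.

\begin{cor}
If $D$ ramifies at a place of odd residue characteristic $q$, then every action of a congruence subgroup on fewer than $q$ points is almost congruence. Given $k$ and a finite group $S$, all homomorphisms from congruence subgroups to $S$ are almost congruence, for all $n\geq2$, with the possible exception of finitely many algebras $D$.
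\end{cor}

\begin{proof}
A symmetric group of degree less than $q$ has order prime to $q$. Only finitely many $D$ have all their ramified finite places dividing $2|S|$.
\end{proof}

\begin{remark}
In case (b), the CSP is now equivalent to the following statement: $C^0$ has no non-abelian finite simple quotient whose order is divisible by every odd residue characteristic at which $D$ ramifies. We have not proved this. Covers of order divisible by $q$ are not described by the stable reduction of the base curve, so Lemma \ref{tame} does not apply to them.
\end{remark}

\begin{remark}
We make no claim when $D$ is split at all odd places, nor about $q$-group quotients when $q$ is the only odd residue characteristic at which $D$ ramifies. If $D_\q$ were split, the plane $\Pi$ of \S4 would be isotropic. The torus $\{\theta_t\}$ would then not fill out the integral steps of the filtration, and Step 2 would fail.
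\end{remark}

\end{document}
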